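\documentclass{amsart}

\usepackage{geometry}
\usepackage{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmcrit}{Theorem \ref{thm:crit}}
\newtheorem*{thmmin}{Theorem \ref{thm:minimal}}
\newtheorem*{thmalg}{Theorem \ref{thm:alg}}
\newtheorem*{cormodel}{Corollary \ref{cor:model}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{expl}[theorem]{Example}

\title[Commensurability of graphs of free groups]{On commensurability of hyperbolic graphs of free groups with cyclic edge groups}
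\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when two hyperbolic groups that split as graphs of free groups with cyclic edge groups are commensurable, and we show that this is decidable. For geometric amalgams of free groups we obtain a complete invariant, consisting of an integer matrix and a projective vector of Euler characteristics. This finishes the classification begun by Crisp--Paoluzzi, Malone, Stark and Dani--Stark--Thomas. We also deduce that two one-ended groups of our class with a common model geometry are commensurable.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Two groups are \emph{commensurable} if a finite index subgroup of the first is isomorphic to a finite index subgroup of the second. For finitely generated groups this relation is finer than quasi-isometry, and it is often the harder one to describe. A quasi-isometry may ignore the Euler characteristics of the parts from which a group is built, whereas a finite cover has to multiply all of them by the same number.

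We consider the class $\cG$ of hyperbolic groups having a finite index subgroup that splits as a finite graph of finitely generated free groups with cyclic edge groups. Its best known members are Lafont's geometric amalgams of free groups \cite{Laf}. A \emph{geometric amalgam} is a connected complex built from finitely many circles and finitely many compact surfaces with non-empty boundary and negative Euler characteristic. Each boundary component is glued homeomorphically to a circle, and each circle receives at least three boundary components. The class $\cG$ also contains the doubles of free groups along maximal cyclic subgroups and many right-angled Coxeter groups.

Quasi-isometries between such groups were studied by Malone \cite{Mal} and by Cashen and Martin \cite{CMar}. Commensurability is understood in the following cases:
\begin{itemize}
\item two closed surfaces glued along a simple closed curve, and a related family of right-angled Coxeter groups, \cite{CP,St};
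\item a special family of geometric amalgams, \cite{Mal};
\item geometric amalgams whose underlying graph is a tree of diameter at most $4$, and right-angled Coxeter groups defined by generalised $\Theta$-graphs or cycles of them, \cite{DST};
\item one-ended groups whose JSJ splitting has no surface vertex, where commensurability coincides with quasi-isometry, \cite{SW}; see also \cite{TT}.
\end{itemize}
As far as we know, the problem has remained open even for geometric amalgams over trees, as well as for groups in which surface vertices and rigid vertices occur together.

Here we solve it for the whole class $\cG$. Our starting point is the method by which Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ,CKZ2} separated commensurability classes of right-angled Artin groups.

\subsection{Main results}\label{sec:main}

The problem reduces to one-ended groups, see Proposition \ref{prop:free}. A one-ended group in $\cG$ is either virtually a closed surface group, or virtually the fundamental group of a \emph{standard amalgam} $X$. This is a complex realising the JSJ splitting. It consists of circles and \emph{pieces}, each piece being an orientable surface or a \emph{rigid} piece, and every peripheral curve of a piece is glued homeomorphically to a circle. These terms, and commensurations of pieces, are defined in Section \ref{sec:basics}.

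A \emph{flag} is an oriented peripheral curve. A \emph{cell} is an oriented circle, an oriented surface piece or a rigid piece. Each cell $u$ has a set of flags $E(u)$. For an oriented circle these are the flags glued to it with matching orientation, for an oriented surface they are the boundary curves with the induced orientation, and for a rigid piece they are all its flags. Thus every flag belongs to exactly two cells.

A \emph{colouring} is a partition of the flags into colours which is invariant under reversal of orientations and never gives the same colour to a flag of a surface and a flag of a rigid piece. A \emph{length function} $x$ assigns a positive real number to each unoriented circle, and so to each flag. We write $x_i(u)$ for the total length of the flags of colour $i$ in $E(u)$.

\begin{defn}[Balanced colouring]
A colouring of a finite disjoint union of amalgams is \emph{balanced} if there is a length function $x$ such that the following hold for all flags $e,e'$ of the same colour.
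\begin{itemize}
\item[(B1)] The oriented circles of $e$ and $e'$ have the same number of flags of each colour.
\item[(B2)] If $e$ and $e'$ belong to oriented surfaces $S$ and $S'$, then $x_i(S)/\chi(S)=x_i(S')/\chi(S')$ for every colour $i$.
\item[(B3)] If $e$ and $e'$ belong to rigid pieces, then some commensuration between these pieces matches $e$ with $e'$ and preserves colours and lengths.
\end{itemize}
\end{defn}

For a given colouring, the conditions on $x$ form a system of linear equations, see Lemma \ref{lem:B3}.

\begin{thmcrit}[Characterisation of commensurability classes]
Let $X$ and $X'$ be standard amalgams. Then $\pi_1X$ and $\pi_1X'$ are commensurable if and only if $X\sqcup X'$ has a balanced colouring in which some colour occurs in both $X$ and $X'$.
\end{thmcrit}

For geometric amalgams the criterion yields a normal form. A \emph{weighted matrix} $M=(\cS,\cC,n,w)$ consists of finite sets $\cS$ and $\cC$ and functions $n\colon\cS\times\cC\to\BZ_{\ge0}$ and $w\colon\cS\to\BR_{>0}$. A geometric amalgam $X$ defines a weighted matrix $M(X)$: here $\cS$ is the set of surfaces, $\cC$ is the set of circles, $n(s,c)$ is the number of boundary components of $s$ glued to $c$, and $w(s)=|\chi(s)|$.

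Call a pair of partitions of $\cS$ and $\cC$ \emph{admissible} if there is $x\colon\cC\to\BR_{>0}$ such that, for all blocks $\sigma\subset\cS$ and $\gamma\subset\cC$,
$$
\sum_{s\in\sigma}n(s,c)\ \text{ is the same for all } c\in\gamma,
\qquad
\frac1{w(s)}\sum_{c\in\gamma}n(s,c)x(c)\ \text{ is the same for all } s\in\sigma.
$$
The \emph{quotient} is the weighted matrix indexed by the blocks in which $n(\sigma,\gamma)$ is the first of these sums and $w(\sigma)=\sum_{s\in\sigma}w(s)$. We show that there is always a coarsest admissible pair, and we denote its quotient by $M_{\min}$. Two weighted matrices are \emph{proportional} if they agree after permuting rows, permuting columns and multiplying $w$ by a constant.

\begin{thmmin}[Complete invariant of geometric amalgams]
Let $X$ and $X'$ be geometric amalgams. Then $\pi_1X$ and $\pi_1X'$ are commensurable if and only if $M(X)_{\min}$ and $M(X')_{\min}$ are proportional.
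\end{thmmin}

This also classifies all the right-angled Coxeter groups which are shown in \cite{DST} to be virtually geometric amalgams. In the presence of rigid pieces the criterion can still be checked effectively.

\begin{thmalg}
There is an algorithm which, given finite presentations of two groups in $\cG$, decides whether they are commensurable.
\end{thmalg}

Finally, we obtain the following statement. Stark and Woodhouse \cite{StW} proved it for geometric amalgams with a single circle, and for groups without surface pieces it follows from \cite{SW}.

\begin{cormodel}
If two one-ended groups in $\cG$ act properly and cocompactly by isometries on the same proper geodesic space, then they are commensurable.
\end{cormodel}

\subsection{Strategy of the proof}

The method of \cite{CKZ} runs as follows. An isomorphism between finite index subgroups identifies their quotient graphs of a canonical tree. Each vertex of the quotient then has a type, which is its pair of images in the two original graphs, and two minimal exponents. Schreier's formula gives linear relations between these numbers, and a comparison of the largest and smallest terms restricts the types that can occur.

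We attach the same data to the JSJ tree. The difficulty is that a circle which meets only surfaces has no preferred length, so there is at first no quantity whose extreme values could be compared. We read the minimal exponents as the transition probabilities of a Markov chain on the circles of $X\sqcup X'$, and take its stationary measure as the length function. The linear relations then say that the ratio of boundary length to Euler characteristic is a harmonic function on the surfaces. The maximum principle gives (B2), see Section \ref{sec:nec}. This step is akin to the passage from a fractional isomorphism of graphs to an equitable partition \cite{RSU}.

In Section \ref{sec:char} we turn a balanced colouring into a common cover. We follow the scheme of Shepherd and Woodhouse \cite{SW}, which combines a version of Leighton's theorem \cite{Lei,Wo} with omnipotence of free groups, and add the surface pieces to it. In Section \ref{sec:alg} we decide (B3) by making effective a finiteness argument of Cashen and Macura \cite{CM}.

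\section{Basics on graphs of free groups}\label{sec:basics}

We fix our terminology and collect the known results that we need.

A \emph{piece} is a finite connected aspherical complex $P$ with non-abelian free fundamental group $F_P$, together with a non-empty family of disjoint embedded circles, the \emph{peripheral curves}, which represent pairwise non-conjugate maximal cyclic subgroups of $F_P$. If $g\in F_P$ lies in the conjugacy class of a flag $e$, the ordered pair of fixed points of $g$ in $\partial F_P$ is a \emph{line over $e$}. In a tree on which $F_P$ acts freely and cocompactly we identify this line with the oriented axis of $g$. Only finitely many lines pass through each vertex.

The \emph{decomposition space} of $P$ is obtained from $\partial F_P$ by identifying the two ends of each line. The piece is \emph{rigid} if this space is connected and has no cut points and no cut pairs. A \emph{surface piece} is a compact orientable surface of negative Euler characteristic with its boundary curves; its decomposition space is a circle. A connected finite cover of a rigid or surface piece is a piece of the same kind, with the same lines.

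\begin{defn}[Commensuration, type, minimal exponents]
A \emph{commensuration} between pieces $P$ and $P'$ is an isomorphism between finite index subgroups of $F_P$ and $F_{P'}$ whose boundary map induces a bijection of the lines. It identifies the flags of the two corresponding covers. Such a flag lies over a flag $e$ of $P$ with some degree $d$, and over a flag $e'$ of $P'$ with some degree $d'$. As in \cite{CKZ}, we call $(e,e')$ its \emph{type} and $d,d'$ its \emph{minimal exponents}, and we say that the commensuration \emph{matches} $e$ with $e'$. The commensuration \emph{preserves colours} if it only matches flags of equal colour. It \emph{preserves lengths} if $d\,x(e)=d'x(e')$ for every flag of the cover.
\end{defn}

If one commensuration matches $e$ with $e'$ and another matches $e'$ with $e''$, then their composition, with a suitable inner automorphism inserted, matches $e$ with $e''$. It preserves colours and lengths if both factors do. By the Dehn--Nielsen--Baer theorem, a commensuration of surface pieces is induced by a homeomorphism of the covers.

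\begin{theorem}[Wise, \cite{Wi}]\label{thm:wise} \
\begin{enumerate}
\item If a hyperbolic group is a finite graph of finitely generated free groups with cyclic edge groups, then all its finitely generated subgroups are separable.
\item Let $g_1,\dots,g_r$ generate pairwise non-conjugate maximal cyclic subgroups of a free group. There is an integer $K\ge1$ such that, for all positive integers $a_1,\dots,a_r$, the group has a finite quotient in which each $g_j$ has order $Ka_j$.
\end{enumerate}
\end{theorem}

\begin{theorem}[JSJ tree, \cite{Bow}, see also \cite{GL}]\label{thm:jsj}
A torsion-free one-ended hyperbolic group $G$, other than a closed surface group, acts cocompactly on a bipartite tree $\cT_G$ with the following properties.
\begin{enumerate}
\item Vertex groups of the first kind are infinite cyclic. Those of the second kind are non-cyclic and quasiconvex, and the edges at such a vertex have pairwise distinct stabilisers, which are maximal cyclic in the vertex group.
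\item A vertex group of the second kind is either the group of a compact surface, with the incident edge groups as its boundary subgroups, or it is elliptic in every splitting of $G$ over cyclic groups. In the latter case it has no free or cyclic splitting in which all incident edge groups are elliptic.
\item Vertices are determined by the limit sets of their stabilisers. Every homeomorphism $\partial G\to\partial G'$ between the boundaries of two such groups respects these sets and induces an isomorphism $\cT_G\to\cT_{G'}$.
\end{enumerate}
\end{theorem}

An \emph{amalgam} is a connected complex $X$ obtained from finitely many circles, surface pieces and rigid pieces by gluing each peripheral curve homeomorphically to a circle. It is \emph{standard} if $\pi_1X$ is as in Theorem \ref{thm:jsj} and the Bass--Serre tree of this decomposition is $\cT_{\pi_1X}$. By (3), connected finite covers of standard amalgams are standard.

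\begin{lemma}\label{lem:standard}
A one-ended group $G\in\cG$ which is not virtually a closed surface group has a finite index subgroup of the form $\pi_1X$, with $X$ a standard amalgam.
\end{lemma}
\begin{proof}
We may assume that $G$ itself is a graph of free groups with cyclic edge groups. By Theorem \ref{thm:jsj}, each non-cyclic vertex group of $\cT_G$ is finitely generated and free, and with its incident edge groups it defines a piece. By a theorem of Cashen \cite{Cas}, a piece which is not a surface and has no free or cyclic splitting relative to its peripheral subgroups is rigid. Theorem \ref{thm:wise}(1) gives a finite index normal subgroup which meets every cyclic vertex group inside all incident edge groups, and every surface vertex group inside its orientation-preserving subgroup. This subgroup is as required.
\end{proof}

\begin{theorem}[Cashen--Macura \cite{CM}, Hagen--Touikan \cite{HT}]\label{thm:model}
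If $P$ is a rigid piece, then $F_P$ acts freely and cocompactly on a locally finite tree $T$ without leaves such that every quasi-isometry of $T$ which preserves the set of lines is at finite distance from a unique automorphism.
\end{theorem}

We fix one such \emph{model tree} $T$ for each class of rigid pieces under line-preserving quasi-isometry. For any piece $P$ in the class, a line-preserving quasi-isometry $F_P\to T$ induces a free cocompact action of $F_P$ on $T$, and any two such actions are conjugate by an automorphism. Hence every flag $e$ of a rigid piece has a well-defined translation length $\lambda(e)\in\BZ_{>0}$. A flag of a commensuration with type $(e,e')$ and minimal exponents $d,d'$ satisfies
\begin{equation}\label{eq:lambda}
d\,\lambda(e)=d'\lambda(e').
\end{equation}

The next lemma is Leighton's theorem for graphs with fins, in the form due to Shepherd and Woodhouse \cite{SW}. We recall its proof, which is Woodhouse's Haar measure argument \cite{Wo}. Families of commensurations may have repeated members.

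\begin{lemma}\label{lem:leighton}
Let $P_1,P_2$ be rigid pieces with coloured flags. Suppose that their groups $F_1,F_2$ act as above on the same model tree $T$ and induce the same colouring of its lines. Let $H$ be the group of automorphisms of $T$ preserving lines and colours.

Then there are a finite family of colour-preserving commensurations between $P_1$ and $P_2$, and a number $t_O>0$ for each $H$-orbit $O$ of lines, with the following property. If the lines over $e_1$ and over $e_2$ lie in $O$, then the flags of type $(e_1,e_2)$ in the family have total $\lambda$-length $t_O\lambda(e_1)\lambda(e_2)$.
\end{lemma}
\begin{proof}
The group $H$ is locally compact and contains the uniform lattice $F_1$, so it has a bi-invariant Haar measure. For $h\in H$ and a vertex $v$, the \emph{germ} of $h$ at $v$ is its restriction to the finite set consisting of $v$ and the edges and lines through $v$. Germs at oriented edges are defined in the same way, using the lines through the edge. The \emph{weight} of a germ is the measure of the set of all $h$ inducing it. This set is a coset of a compact open subgroup, so ratios of weights are rational. The group $F_1\times F_2$ acts freely on germs, preserves weights and has finitely many orbits. Rescale the measure so that all weights are integers.

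An orbit of vertex germs is a star equipped with maps to $F_1\backslash T$ and $F_2\backslash T$. Take as many copies of it as its weight. The weight of an edge germ is the total weight of its extensions to either endpoint, so we can pair off the half-edges of these stars according to their edge germs. The resulting finite graph covers both $F_1\backslash T$ and $F_2\backslash T$, and the germs identify the lifts of the peripheral cycles, preserving colours. Its components form the required family.

There are $\lambda(e_j)$ orbits under $F_j$ of pairs $(\ell_j,v_j)$, where $\ell_j$ is a line over $e_j$ and $v_j$ is a vertex of $\ell_j$. The total length of type $(e_1,e_2)$ is the sum, over representatives of these orbits, of the measures of the sets $\{h: h\ell_1=\ell_2,\ hv_1=v_2\}$. Let $\tau$ be the least positive amount by which $H$ translates a line of $O$ along itself. Exactly $\lambda(e_1)\lambda(e_2)/\tau$ of these sets are non-empty. Each of them has the measure of the pointwise stabiliser of a line of $O$, which is compact and open.
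\end{proof}

\section{Necessary conditions for commensurability}\label{sec:nec}

\subsection{Linear relations between minimal exponents}

We first record, in abstract form, the relations satisfied by the degrees in a finite cover.

\begin{defn}[Morphism]
A \emph{morphism} $p\colon\hat M\to M$ of weighted matrices, of \emph{degree} $N>0$, consists of surjections $p\colon\hat\cS\to\cS$ and $p\colon\hat\cC\to\cC$ and a function $d\colon\hat\cC\to\BR_{>0}$ such that, for all values of the free indices,
\begin{gather}
\sum_{p\hat c=c}d(\hat c)=N,\qquad \sum_{p\hat s=s}\hat w(\hat s)=Nw(s),\label{eq:M1}\\
\sum_{p\hat s=s}\hat n(\hat s,\hat c)=n(s,p\hat c),\label{eq:M2}\\
\frac{1}{\hat w(\hat s)}\sum_{p\hat c=c}\hat n(\hat s,\hat c)d(\hat c)=\frac{n(p\hat s,c)}{w(p\hat s)}.\label{eq:M3}
\end{gather}
\end{defn}

Morphisms compose: one multiplies the degrees and multiplies the functions $d$. If both surjections are bijective, then $\hat M$ and $M$ are proportional.

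For an amalgam $X$, let $M^{\pm}(X)$ be the weighted matrix indexed by the oriented surface pieces and the oriented circles, with $n(S,c)=|E(S)\cap E(c)|$ and $w(S)=|\chi(S)|$.

\begin{lemma}\label{lem:cover}
An $N$-sheeted cover $\hat X\to X$ of amalgams induces a morphism $M^\pm(\hat X)\to M^\pm(X)$ of degree $N$, in which $d(\hat c)$ is the degree of $\hat c$ over its image. The same holds for geometric amalgams and the matrices $M(\hat X)$ and $M(X)$.
\end{lemma}
\begin{proof}
By Schreier's formula a surface $\hat s$ covers $p\hat s$ with degree $\hat w(\hat s)/w(p\hat s)$. So \eqref{eq:M1} counts the sheets over a circle and over a surface, and \eqref{eq:M3} counts the sheets of $\hat s$ over the boundary curves of $p\hat s$ glued to $c$. Equation \eqref{eq:M2} holds because the curves glued to $\hat c$ correspond bijectively to those glued to $p\hat c$.
\end{proof}

Consider now two morphisms $p\colon\hat M\to M$ and $p'\colon\hat M\to M'$, with degrees $N,N'$ and functions $d,d'$. Let $\Psi_\cC$ be the graph with vertex set $\cC\sqcup\cC'$ in which every $\hat c\in\hat\cC$ is an edge joining $p\hat c$ to $p'\hat c$. Define $\Psi_\cS$ in the same way. Let $\bar\cC$ and $\bar\cS$ be the sets of connected components of these graphs. The following proposition is the main step of the paper.

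\begin{prop}\label{prop:push}
There are a weighted matrix $\bar M=(\bar\cS,\bar\cC,\bar n,\bar w)$ and a function $x\colon\cC\sqcup\cC'\to\BR_{>0}$, both canonically determined by $p$ and $p'$, such that the natural maps together with $x$ are morphisms $M\to\bar M$ and $M'\to\bar M$.

Moreover, if a positive function $\Lambda$ on the vertices of a component $\gamma\in\bar\cC$ satisfies $d(\hat c)\Lambda(p\hat c)=d'(\hat c)\Lambda(p'\hat c)$ for all edges $\hat c$ of $\gamma$, then $x$ is proportional to $\Lambda$ on $\gamma$.
\end{prop}
\begin{proof}
Consider the random walk on $\Psi_\cC$ which leaves a vertex of $\cC$ along an edge $\hat c$ with probability $d(\hat c)/N$, and leaves a vertex of $\cC'$ along $\hat c$ with probability $d'(\hat c)/N'$. This is a Markov chain by \eqref{eq:M1}. It is irreducible on each component $\gamma$, so it has a positive stationary vector $y$ there, unique up to a factor. The walk alternates between the two sides of $\gamma$, so they have the same mass, which we normalise to be $1$. Put $x=y/N$ on $\cC$ and $x=y/N'$ on $\cC'$. Stationarity reads
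\begin{equation}\label{eq:stat}
N'x(c')=\sum_{p'\hat c=c'}d(\hat c)\,x(p\hat c),\qquad Nx(c)=\sum_{p\hat c=c}d'(\hat c)\,x(p'\hat c).
\end{equation}
By \eqref{eq:M1}, a function $\Lambda$ as in the statement also satisfies \eqref{eq:stat}. This proves the last assertion.

Fix $\gamma$. For $s\in\cS$ put
$$
\mu(s)=\frac1{w(s)}\sum_{c\in\gamma\cap\cC}n(s,c)x(c),
$$
and define $\mu$ on $\cS'$ in the same way. Let $s'\in\cS'$. Using \eqref{eq:M3} for $p$, then \eqref{eq:M2} for $p'$, and then \eqref{eq:stat}, we get
\begin{align*}
\sum_{p'\hat s=s'}\hat w(\hat s)\mu(p\hat s)
&=\sum_{p'\hat s=s'}\ \sum_{\hat c\in\gamma}\hat n(\hat s,\hat c)\,d(\hat c)\,x(p\hat c)\\
&=\sum_{\hat c\in\gamma}n'(s',p'\hat c)\,d(\hat c)\,x(p\hat c)
=N'w'(s')\mu(s').
\end{align*}
By \eqref{eq:M1}, the coefficients $\hat w(\hat s)$ on the left add up to $N'w'(s')$. So $\mu(s')$ is an average, with positive coefficients, of the values of $\mu$ at all neighbours of $s'$ in $\Psi_\cS$. By symmetry the same holds at the vertices of $\cS$. On a component $\sigma$ of $\Psi_\cS$, the set where $\mu$ is largest is therefore closed under passing to neighbours. Hence $\mu$ is constant on $\sigma$.

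For an edge $\hat c$ of $\gamma$, equation \eqref{eq:M2} gives
$$
\sum_{s\in\sigma\cap\cS}n(s,p\hat c)=\sum_{\hat s\in\sigma}\hat n(\hat s,\hat c)=\sum_{s'\in\sigma\cap\cS'}n'(s',p'\hat c).
$$
Since $\gamma$ is connected, this number depends only on $\sigma$ and $\gamma$. Call it $\bar n(\sigma,\gamma)$, and put $\bar w(\sigma)=\sum_{\hat s\in\sigma}\hat w(\hat s)$. The map $M\to\bar M$ now satisfies \eqref{eq:M2}, and it satisfies \eqref{eq:M1} with degree $1/N$. Summing $w(s)\mu(s)$ over $s\in\sigma\cap\cS$ shows that the constant value of $\mu$ on $\sigma$ is $\bar n(\sigma,\gamma)/\bar w(\sigma)$, which is \eqref{eq:M3}. The same argument applies to $M'$.
\end{proof}

\subsection{Commensurability invariant: the minimal matrix}

\begin{corollary}\label{cor:min}
Every weighted matrix $M$ has a coarsest admissible pair of partitions, and there is a morphism $M\to M_{\min}$. If there is a morphism $\hat M\to M$, then $\hat M_{\min}$ and $M_{\min}$ are proportional.
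\end{corollary}
\begin{proof}
The fibres of a morphism form an admissible pair, with $x=d$. Conversely, given an admissible pair, rescale $x$ to have sum $1$ on each block. This gives a morphism of degree $1$ onto the quotient. Applying Proposition \ref{prop:push} to two such morphisms and composing, we see that any two admissible pairs have a common admissible coarsening. So there is a coarsest pair.

Now apply Proposition \ref{prop:push} to $\hat M\to\hat M_{\min}$ and $\hat M\to M\to M_{\min}$. We obtain morphisms from $\hat M_{\min}$ and from $M_{\min}$ to the same matrix. Both are bijective, as otherwise composition would give a coarser admissible pair.
\end{proof}

\subsection{Existence of balanced colourings}

We begin by separating the two parts of (B3).

\begin{lemma}\label{lem:B3}
Condition {\rm(B3)} holds if and only if, for all flags $e,e'$ of rigid pieces having the same colour,
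\begin{enumerate}
\item some colour-preserving commensuration matches $e$ with $e'$, and
\item $x(e)/\lambda(e)=x(e')/\lambda(e')$.
\end{enumerate}
In particular, the length function of a balanced colouring can be chosen with integer values.
\end{lemma}
\begin{proof}
By \eqref{eq:lambda}, a commensuration preserves lengths if and only if the equality in (2) holds for all pairs that it matches. This gives the equivalence. Conditions (B2) and (2) are homogeneous linear equations in $x$ with rational coefficients. If they have a positive real solution, then they have a positive integer solution.
\end{proof}

\begin{prop}\label{prop:nec}
Let $X,X'$ be standard amalgams with commensurable fundamental groups. Then $X\sqcup X'$ has a balanced colouring in which every colour occurs in both $X$ and $X'$.
\end{prop}
\begin{proof}
Take connected finite covers $\hat X\to X$ and $\hat X'\to X'$ with an isomorphism $\pi_1\hat X\to\pi_1\hat X'$. By Theorem \ref{thm:jsj}(3) it induces an equivariant isomorphism of JSJ trees. So it identifies the circles, pieces and flags of $\hat X$ with those of $\hat X'$, and each piece of $\hat X$ defines a commensuration between its images in $X$ and $X'$. On surface pieces this commensuration comes from a homeomorphism, so $M^\pm(\hat X)$ is identified with $M^\pm(\hat X')$.

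Apply Proposition \ref{prop:push} to the two morphisms $p,p'$ given by Lemma \ref{lem:cover}. Reversal of all orientations is a symmetry of $p$ and $p'$, so it preserves $x$. Thus $x$ is a length function on $X\sqcup X'$.

If $S$ is an oriented surface and $c$ is an oriented circle, colour each flag of $E(S)\cap E(c)$ by the pair consisting of the components of $S$ in $\Psi_\cS$ and of $c$ in $\Psi_\cC$. Colour the flags of rigid pieces by the classes of the equivalence relation generated by $p\hat e\sim p'\hat e$, where $\hat e$ runs over the flags of rigid pieces of $\hat X$. Every colour occurs on both sides.

The circles of two flags of equal colour lie in one component of $\Psi_\cC$. Each edge $\hat c$ of this graph gives a colour-preserving bijection $E(p\hat c)\to E(p'\hat c)$, and (B1) follows. If $S\in\sigma$ and $i=(\sigma,\gamma)$, then \eqref{eq:M3} gives $x_i(S)/|\chi(S)|=\bar n(\sigma,\gamma)/\bar w(\sigma)$, and (B2) follows.

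Let $\Lambda(c)$ be the sum of $\lambda(e)$ over those flags $e\in E(c)$ which belong to rigid pieces. By \eqref{eq:lambda}, we have $d(\hat c)\Lambda(p\hat c)=d'(\hat c)\Lambda(p'\hat c)$ for every $\hat c$. If $\hat c$ meets a rigid piece, then $\Lambda$ is positive on the component of $\hat c$, so $x$ is proportional to $\Lambda$ there. Hence $d(\hat c)x(p\hat c)=d'(\hat c)x(p'\hat c)$. The commensurations defined by the rigid pieces of $\hat X$ therefore preserve lengths as well as colours. Composing them and their inverses gives (B3).
\end{proof}

A common model geometry leads to the same conclusion.

\begin{prop}\label{prop:geom}
Let $X,X'$ be standard amalgams whose fundamental groups act properly and cocompactly by isometries on a proper geodesic space $Z$. Then $X\sqcup X'$ has a balanced colouring in which every colour occurs in both $X$ and $X'$.
\end{prop}
\begin{proof}
The space $Z$ is hyperbolic, and $\partial Z$ is the boundary of both groups. By Theorem \ref{thm:jsj}(3), the two JSJ trees are identified with one tree $\cT$ on which $I=\operatorname{Isom}(Z)$ acts. A flag of $X$ is a $\pi_1X$-orbit of pairs consisting of an edge of $\cT$ and an ordering of the two limit points of its stabiliser, and similarly for $X'$. Colour a flag by the $I$-orbit of such a pair. Every colour then occurs on both sides. Let $x(c)$ be the stable translation length on $Z$ of a generator of $\pi_1c$. The flags of an oriented circle correspond bijectively to the edges at a vertex of $\cT$, so (B1) holds.

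Let $e_1,e_2$ have the same colour, and let $F_1,F_2$ be the groups of their pieces. After a conjugation in $I$, both groups fix the same vertex $v$ of $\cT$, and some line $\ell$ lies over both $e_1$ and $e_2$. The stabiliser $I_v$ preserves the union $Z_v$ of all geodesics with both ends in the limit set of $v$. The groups $F_1,F_2$ act properly and coboundedly on $Z_v$.

\emph{Case 1: the pieces are rigid.} Fix a line-preserving quasi-isometry from $Z_v$ to the model tree $T$. It turns the elements of $I_v$ into quasi-isometries of $T$ with uniform constants. By Theorem \ref{thm:model}, each is at finite distance from an automorphism, and this distance is bounded in terms of the constants. So $I_v$ acts on $T$, preserving colours, and the map $Z_v\to T$ is equivariant up to a uniformly bounded error. Lemma \ref{lem:leighton} gives a colour-preserving commensuration matching $e_1$ with $e_2$.

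Let $g_j\in F_j$ be the generator of the stabiliser of $\ell$ which translates in the positive direction. For fixed $z\in Z_v$ and $t\in T$, and for $a,b\ge0$, we have
$$
d_Z(g_1^az,g_2^bz)=|a\,x(e_1)-b\,x(e_2)|+O(1),\qquad d_T(g_1^at,g_2^bt)=|a\lambda(e_1)-b\lambda(e_2)|+O(1).
$$
Let $a,b\to\infty$ with the first distance bounded. The second is then bounded too, so $x(e_1)/\lambda(e_1)=x(e_2)/\lambda(e_2)$. Now (B3) follows from Lemma \ref{lem:B3}.

\emph{Case 2: the pieces are surfaces.} Let $I^+\le I_v$ be the subgroup preserving the orientation of the decomposition space, which is a circle. It contains $F_1$ and $F_2$. Represent each line by the union of the geodesics of $Z$ joining its ends. A bounded set meets only finitely many lines.

Choose a line $\ell'$ different from $\ell$ and its reverse, and let $J\le I^+$ be the stabiliser of the pair $(\ell,\ell')$. The points within a given distance of both lines form a bounded set. So $J$ has bounded orbits in $Z$, and hence finite orbits on lines. As $J$ fixes a point of the circle and preserves its orientation, it fixes every line. The lines are dense, so $J$ is the kernel of the action of $I^+$ on the limit set of $v$.

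There are only finitely many $F_j$-orbits of pairs of lines at a given distance. Therefore $F_1$ and $F_2$ embed with finite index in $I^+/J$. The intersection of their images is a colour-preserving commensuration matching $e_1$ with $e_2$. If it takes $g_1$ to $g_2$, then $g_1^{-m}g_2^m\in J$ for all $m$, so $g_1$ and $g_2$ have the same translation length. Thus it preserves lengths. The corresponding homeomorphism of covers preserves the orientations defined by $e_1$ and $e_2$. Since the ratios $x_i(S)/\chi(S)$ do not change in finite covers, (B2) follows.
\end{proof}

\section{Characterisation of commensurability classes}\label{sec:char}

\subsection{Construction of a common cover}

In this subsection $X$ and $X'$ are amalgams, not necessarily standard. We fix a balanced colouring of $X\sqcup X'$ in which some colour occurs on both sides, and an integer length function $x$ for it.

Call two cells of the same kind \emph{similar} if they have flags of a common colour. Each of (B1), (B2) and (B3) implies that similar cells $u,u'$ have proportional vectors $(x_i(u))_i$ and $(x_i(u'))_i$. In particular they have the same set of colours, so similarity is an equivalence relation. Since $X$ and $X'$ are connected, it follows that every colour occurs on both sides.

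Let $x_i(X)$ be the total length of the flags of $X$ of colour $i$. For flags $e$ of $X$ and $e'$ of $X'$ put
$$
m(e,e')=\frac{x(e)x(e')}{x_i(X)}\quad\text{if both have colour } i,
$$
and put $m(e,e')=0$ if their colours differ. Reversing both flags does not change $m(e,e')$.

If the colour $i$ occurs in a cell $u$ of $X$, then $x_i(X)$ is the sum of $x_i$ over the cells of $X$ similar to $u$. So $x_i(u)/x_i(X)$ is the same for all colours $i$ occurring in $u$. Consequently, for similar cells $u$ of $X$ and $u'$ of $X'$,
\begin{equation}\label{eq:m}
m(e,e')=\mathrm{const}\cdot\frac{x(e)x(e')}{x_i(u)}\qquad\text{for } e\in E(u),\ e'\in E(u') \text{ of colour } i,
\end{equation}
with a constant that does not depend on $i$, $e$ or $e'$.

\begin{lemma}\label{lem:local}
Let $u$ in $X$ and $u'$ in $X'$ be similar oriented surfaces or similar rigid pieces. For every sufficiently divisible $L$ there is a non-empty finite family of commensurations between the underlying pieces, orientation-preserving in the case of surfaces, such that
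\begin{enumerate}
\item every flag of the family has length $L$, whether measured in $X$ or in $X'$;
\item for $(e,e')\in E(u)\times E(u')$, the number of flags of type $(e,e')$ is proportional to $m(e,e')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $u=S$ and $u'=S'$ are surfaces. By Theorem \ref{thm:wise}(2), they have connected covers, of degrees $D$ and $D'$, all of whose boundary curves have length $L$. The first cover has $b_e=Dx(e)/L$ boundary curves over $e$, and the second has $b_{e'}=D'x(e')/L$ boundary curves over $e'$. For large $L$ the number of boundary curves of each cover is at most the absolute value of its Euler characteristic, so both covers have positive genus. Hence they have connected cyclic covers of every degree which are trivial over the boundary.

We may therefore multiply $D$ and $D'$ by arbitrary positive integers. Arrange that $D\chi(S)=D'\chi(S')$. By (B2), the two covers then have the same number $b_i=Dx_i(S)/L$ of boundary curves of each colour $i$. Arrange also that the numbers
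$$
\frac{b_eb_{e'}}{b_i}=\frac{D'}{L}\cdot\frac{x(e)x(e')}{x_i(S)},
$$
for $e,e'$ of colour $i$, are integers. Their sums over $e'$ and over $e$ are $b_e$ and $b_{e'}$ respectively. So there is a bijection between the boundary curves of the two covers with exactly $b_eb_{e'}/b_i$ pairs of type $(e,e')$. The covers have the same genus, so an orientation-preserving homeomorphism induces this bijection. By \eqref{eq:m} it is as required.

Suppose now that $u=P$ and $u'=P'$ are rigid. By (B3) and Theorem \ref{thm:model} we are in the situation of Lemma \ref{lem:leighton}, and the $H$-orbits of lines are exactly the colours. By Lemma \ref{lem:B3}, the ratio $x/\lambda$ is constant on each colour. So the family given by Lemma \ref{lem:leighton} preserves lengths, and its flags of type $(e,e')$ have total length $t_ix(e)x(e')$, where $t_i$ depends only on the colour $i$. Summing over $e$ gives $D'x(e')$, where $D'$ is the total degree of the family over $P'$. Thus $t_i=D'/x_i(P)$, and by \eqref{eq:m} the total lengths are proportional to $m(e,e')$.

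By Theorem \ref{thm:wise}(2), each member of the family can be restricted to a finite index subgroup in which all flags have length $L$. This multiplies its contribution to every type by the index. Repeat the restricted members so that all contributions are multiplied by the same number. The new family satisfies (1) and (2).
\end{proof}

\begin{prop}\label{prop:suff}
The groups $\pi_1X$ and $\pi_1X'$ are commensurable.
\end{prop}
\begin{proof}
Choose $L$ divisible by all lengths and suitable for all pairs in Lemma \ref{lem:local}. Let $c$ in $X$ and $c'$ in $X'$ be similar oriented circles. For each colour-preserving bijection $\beta\colon E(c)\to E(c')$, take an oriented circle of length $L$ covering both $c$ and $c'$. Give it one \emph{slot} of type $(e,\beta e)$ for every $e\in E(c)$. Such bijections exist by (B1), and the proportion of them taking $e$ to a given $e'$ of the same colour $i$ is $x(c)/x_i(c)$. By \eqref{eq:m}, the number of slots of type $(e,e')$ in this family is proportional to $m(e,e')$.

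We now have a family for every pair $(u,u')$ of similar cells. For circles and surfaces, we keep only one of each two pairs that differ by reversing both orientations, and regard its family as serving both. All proportionality constants are positive and rational. So we can take copies of the families in such a way that, for some $N$ and for every type $(e,e')$, the number of flags of this type and the number of slots of this type both equal $Nm(e,e')$. Choose a type-preserving bijection between flags and slots which commutes with reversal.

Glue the covers of the pieces of $X$ to the new circles according to this bijection. A new circle over $c$ receives exactly one curve over each $e\in E(c)$. This curve has the same degree $L/x(c)$ as the circle, so the gluing map of $X$ lifts. The result is a finite cover $\hat X\to X$. Using the covers of the pieces of $X'$ instead, we get a finite cover $\hat X'\to X'$. The two covers have the same underlying graph. The commensurations identify their vertex groups and match the oriented peripheral curves glued to each slot. Hence corresponding components of $\hat X$ and $\hat X'$ have isomorphic fundamental groups.
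\end{proof}

\subsection{The classification}

\begin{theorem}[Characterisation of commensurability classes]\label{thm:crit}
Let $X$ and $X'$ be standard amalgams. Then $\pi_1X$ and $\pi_1X'$ are commensurable if and only if $X\sqcup X'$ has a balanced colouring in which some colour occurs in both $X$ and $X'$.
\end{theorem}
\begin{proof}
Combine Propositions \ref{prop:nec} and \ref{prop:suff}.
\end{proof}

\begin{corollary}\label{cor:model}
If two one-ended groups in $\cG$ act properly and cocompactly by isometries on the same proper geodesic space, then they are commensurable.
\end{corollary}
\begin{proof}
The groups are quasi-isometric. If one is virtually a closed surface group, then so is the other, and we are done. Otherwise apply Lemma \ref{lem:standard} and Propositions \ref{prop:geom} and \ref{prop:suff}.
\end{proof}

\begin{theorem}[Complete invariant of geometric amalgams]\label{thm:minimal}
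Let $X$ and $X'$ be geometric amalgams. Then $\pi_1X$ and $\pi_1X'$ are commensurable if and only if $M(X)_{\min}$ and $M(X')_{\min}$ are proportional.
\end{theorem}
\begin{proof}
Geometric amalgams with isomorphic fundamental groups are homeomorphic \cite{Laf}. So if the groups are commensurable, then $X$ and $X'$ have a common finite cover, and Lemma \ref{lem:cover} and Corollary \ref{cor:min} apply.

For the converse, take the orientation double cover of each surface of $X$ and two oppositely oriented copies of each circle. Glue each oriented boundary curve to the copy with matching orientation. This gives a double cover of $X$. Replacing $X$ by a component of it, which by Corollary \ref{cor:min} changes $M(X)_{\min}$ only up to proportionality, we may assume that the surfaces and circles of $X$ are compatibly oriented. Do the same for $X'$.

By hypothesis there are morphisms from $M(X)$ and $M(X')$ to one weighted matrix. Use their functions $d$ as the length function. Colour a flag by the image of its surface, the image of its circle, and a sign recording its orientation. Then \eqref{eq:M2} is (B1) and \eqref{eq:M3} is (B2), so Proposition \ref{prop:suff} applies.
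\end{proof}

\begin{expl}
Suppose that $X$ has one circle and that every surface has one boundary component. The coarsest admissible pair groups together the surfaces of equal Euler characteristic. So the invariant amounts to the list of Euler characteristics up to order and scale, in agreement with \cite{DST}.

If there are $k$ surfaces and they are all homeomorphic, the minimal matrix is the $1\times1$ matrix $(k)$. An arbitrary geometric amalgam lies in this commensurability class if and only if every circle receives $k$ boundary curves and the system
$$
\sum_{c\in\cC}n(s,c)x(c)=|\chi(s)|,\qquad s\in\cS,
$$
has a positive solution. For instance, take circles $c_1,\dots,c_r$ and join $c_j$ to $c_{j+1}$ by a surface with two boundary components and Euler characteristic $-b_j$. Bring the number of curves at $c_j$ up to $k$ using surfaces with one boundary component and Euler characteristic $-a_j$. The underlying graph is a tree of diameter $2r$, and the amalgam lies in the above class exactly when $b_j=a_j+a_{j+1}$ for all $j$.
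\end{expl}

It remains to treat free products. The argument is of a familiar kind, compare \cite{BJN,Wh}. Let $G$ be a non-cyclic hyperbolic graph of free groups with cyclic edge groups, with Grushko decomposition $G=A_1*\dots*A_k*F_r$. The factors $A_j$ are one-ended groups of the same kind. They have negative Euler characteristic by Lemma \ref{lem:standard}, and so $\chi(G)=\sum\chi(A_j)-(k+r-1)<0$. For a commensurability class $\alpha$, put $\chi_\alpha(G)=\sum_{A_j\in\alpha}\chi(A_j)$.

\begin{prop}\label{prop:free}
Two such groups $G$ and $G'$ are commensurable if and only if $\chi_\alpha(G)/\chi(G)=\chi_\alpha(G')/\chi(G')$ for all $\alpha$.
\end{prop}
\begin{proof}
By Kurosh's theorem, passing to a subgroup of index $N$ multiplies $\chi$, each $\chi_\alpha$ and $k+r-1$ by $N$. So the condition is necessary.

Suppose that it holds. The ratios add up to $1$ exactly when the group is one-ended, and in that case there is nothing to prove. So let $k+r\ge2$. For each $\alpha$ that occurs, choose a group $B_\alpha$ isomorphic to a proper finite index subgroup of every factor of $G$ and $G'$ lying in $\alpha$. Let $G$ act on a finite set so that each $A_j\in\alpha$ acts as on a union of copies of $A_j/B_\alpha$. A point stabiliser, of index $N$, is a free product of $k_1\le kN/2$ copies of the groups $B_\alpha$ and a free group of rank $N(k+r-1)+1-k_1\ge1$. It maps onto $\BZ$ killing the one-ended factors, so it has subgroups of every finite index which are again free products of copies of the $B_\alpha$ and a free group. The same holds for $G'$.

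Choose two such subgroups, one in $G$ and one in $G'$, with equal Euler characteristics. They have the same values of $\chi_\alpha$, hence the same number of factors $B_\alpha$ for each $\alpha$, and hence the same free rank. So they are isomorphic.
\end{proof}

\section{Decidability of commensurability}\label{sec:alg}

\subsection{Commensurations of rigid pieces}

Our goal is to decide condition (1) of Lemma \ref{lem:B3}. A piece is given by a basis of its group and a list of peripheral words. Cashen and Macura \cite{CM} derive rigidity from the finiteness, modulo the group, of a set of small indecomposable cut sets. We need a version of their argument with computable bounds.

\begin{lemma}\label{lem:K}
Given rigid pieces $P$ and $P'$, with Cayley trees $T$ and $T'$, one can compute $K$ such that every homeomorphism $\partial T\to\partial T'$ inducing a bijection of the lines is the boundary map of a $(K,K)$-quasi-isometry.
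\end{lemma}
\begin{proof}
In this proof lines are unoriented. Choose $k$ such that at most $k$ lines pass through any edge of $T$ or $T'$. Let $\rho$ be the larger of the two ranks, and put $Q=2\rho\cdot3^k$. Then we have the following pigeonhole principle.
\begin{itemize}
\item[$(*)$] Suppose that, for each of $Q+1$ oriented edges, every line through that edge is given one of three marks. Then two of these edges have the form $f$ and $gf$, where the group element $g$ carries the marks at $f$ to the marks at $gf$.
\end{itemize}

A \emph{cut} is a non-empty proper clopen subset $A\subset\partial T$. Its \emph{weight} $|A|$ is the number of lines with exactly one end in $A$. Rigidity gives $|A|\ge3$. Each edge divides $\partial T$ into two \emph{halves}, which are cuts of weight at most $k$. We say that $A$ has \emph{radius $R$ about} a vertex $v$ if membership of an end in $A$ depends only on the first $R$ edges of the ray from $v$ to that end.

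Call $A$ \emph{reducible} if $A$ or its complement is a disjoint union of two cuts $A_1,A_2$ such that at most one line joins $A_1$ to $A_2$. In that case $|A_1|+|A_2|\le|A|+2$, so both $A_j$ have smaller weight than $A$. Let $\cI$ be the set of irreducible cuts of weight at most $k$.

\emph{Step 1. Every $A\in\cI$ has radius $(2k+1)(Q+1)$ about some vertex.}

Call an edge \emph{mixed} if each of its halves meets both $A$ and its complement. If no edge is mixed, then $A$ has radius $1$ about some vertex: keep moving into a half that meets both sets, and note that this walk never backtracks and must stop, as $A$ is clopen. Otherwise the mixed edges form a subtree, and each half hanging off this subtree lies in $A$ or in its complement. So it suffices to exclude a path of $(2k+1)(Q+1)$ mixed edges.

Suppose there is such a path, and orient it. Mark each line by the number of its ends that lie in $A$. Since $A$ is irreducible, at least two lines marked $2$ and at least two lines marked $0$ pass through each mixed edge. The ends of the lines marked $1$ project to at most $2k$ vertices of the path. So some subpath of $Q+1$ edges has none of these vertices in its interior. Take $f$ and $gf$ in this subpath as in $(*)$, with $f$ first. Let $U$ be the set of ends which branch off between $f$ and $gf$. No line marked $1$ has an end in $U$.

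The sets $g^jU$, $j\in\BZ$, partition $\partial T\setminus\{g^{\pm\infty}\}$. The set $B=\bigcup_jg^j(A\cap U)$ is open, and so is its complement in $\partial T\setminus\{g^{\pm\infty}\}$. Let $\ell$ be a line other than the axis of $g$; its ends differ from $g^{\pm\infty}$. If $\ell$ contains none of the edges $g^jf$, then some $g^{-j}\ell$ has both ends in $U$, so $B$ contains both ends of $\ell$ or neither. Otherwise $\ell$ contains $g^jf$ exactly for $j_1\le j\le j_2$. By the choice of $g$, the lines $g^{-j}\ell$ with $j_1-1\le j\le j_2$ all have the same mark. The first of them has its backward end in $U$, and the last has its forward end in $U$. So the mark is $2$ or $0$, and accordingly $B$ contains both ends of $\ell$ or neither.

Applying this to lines through $f$, we see that $B$ and its complement are non-empty. Hence the image of $\{g^{\pm\infty}\}$ disconnects the decomposition space, which contradicts rigidity.

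\emph{Step 2. If a reducible cut $A$ has radius $R$ about $v$, then $A_1$ and $A_2$ can be chosen of radius $R+Q$ about $v$.}

Say $A=A_1\sqcup A_2$, and consider the partition of $\partial T$ into $A_1$, $A_2$ and the complement of $A$. Direct all edges away from $v$, and call an edge \emph{split} if its forward half is not contained in one part. Choose $A_1,A_2$ with the least number of split edges. If the claim fails, then the first $R+Q$ edges of some ray from $v$ are split. The forward halves of the last $Q+1$ of them lie in $A$. At each of these $Q+1$ edges, mark a line by the part containing its forward end. Take $f$ and $gf$ as in $(*)$, with $f$ first.

Replace the partition of the forward half of $f$ by the pull-back under $g$ of the partition of the forward half of $gf$. The ends of the lines through $f$ stay in their parts, and the number of lines joining $A_1$ to $A_2$ does not increase. Each $A_j$ had weight at least $3$, so it contained an end of a line whose other end is outside $A$. That end stays in $A_j$, so $A_j$ remains non-empty. But the number of split edges has decreased, a contradiction.

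\emph{Step 3. Comparison of cross-ratios.}

Start with a half of an edge $f$ and apply Step 2 repeatedly. Weights decrease, so the process has depth at most $k$. Thus this half lies in the Boolean algebra generated by the members of $\cI$ which have radius $1+kQ$ about an endpoint of $f$. Put $R=(2k+1)(Q+1)$, which is at least $1+kQ$.

For four distinct ends, let $\delta=\delta(ab|cd)$ be the number of edges separating $a,b$ from $c,d$. Let $\nu$ be the number of $A\in\cI$ which contain $a,b$ and contain neither $c$ nor $d$. We claim that
$$
\delta/C-C\le\nu\le C\delta+C
$$
for a computable $C$.

By Step 1, a cut counted by $\nu$ has radius $R$ about some vertex. This vertex is within $R$ of each of the four geodesics from $\{a,b\}$ to $\{c,d\}$. All such vertices lie within $R$ of one segment of length $\delta$, which gives the upper bound.

For the lower bound, let $f$ be one of the $\delta$ separating edges, at distance more than $R$ from both ends of the segment that they form. Some $A\in\cI$ of radius $R$ about an endpoint of $f$ contains $a$ and not $c$. It then contains $b$ and not $d$. Two such edges at distance more than $2R$ give different cuts, since these cuts disagree on an end which branches off midway between the edges. This proves the claim.

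A homeomorphism $h\colon\partial T\to\partial T'$ as in the statement preserves $\nu$. So $h$ and $h^{-1}$ increase $\delta$ by at most a computable affine function.

\emph{Step 4. The quasi-isometry.}

As in \cite{Pau}, choose for each vertex $v$ of $T$ three ends with median $v$, and send $v$ to the median of their images under $h$. The distance between the medians of $(a,b,c)$ and $(a,b,d)$ is $\delta(ac|bd)+\delta(ad|bc)$. Two triples with equal or adjacent medians are joined by at most seven such changes of one end, each moving the median by at most $1$. By Step 3, our map is therefore Lipschitz and independent of the choices up to a bounded error, with computable constants. The same holds for the map defined by $h^{-1}$, which is a coarse inverse. The boundary map is $h$.
\end{proof}

\begin{lemma}\label{lem:decide}
Given rigid pieces $P,P'$ with coloured flags, and flags $e$ of $P$ and $e'$ of $P'$, one can decide whether some colour-preserving commensuration matches $e$ with $e'$, and find one if it does.
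\end{lemma}
\begin{proof}
Such a commensuration exists if and only if some quasi-isometry of the Cayley trees induces a colour-preserving bijection of lines taking a line over $e$ to a line over $e'$. One implication is clear, and the other follows from Theorem \ref{thm:model} and Lemma \ref{lem:leighton}. We run two searches in parallel.

The first enumerates the isomorphisms between finite index subgroups of $F_P$ and $F_{P'}$ and tests each one on the peripheral conjugacy classes. It halts exactly when the required commensuration exists.

The second looks for an obstruction to the quasi-isometry. By Lemma \ref{lem:K} we may require it to have constants $(K,K)$. Composing with translations, we may require that it takes $1$ to $1$ and takes a fixed line over $e$ to a line over $e'$. By the Morse lemma, the image of each line follows the corresponding line, in the same direction, within a computable distance. Regard the images of the vertices, and the images and preimages of the lines, as unknowns. Each unknown ranges over a computable finite set. The requirements form a computable list of conditions, each involving finitely many unknowns. By compactness, if they cannot all be met, then some finite part of the list cannot be met. The second search looks for such a part. It halts exactly when the quasi-isometry does not exist.
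\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{thm:alg}
There is an algorithm which, given finite presentations of two groups in $\cG$, decides whether they are commensurable.
\end{theorem}
\begin{proof}
By enumerating finite index subgroups and Tietze transformations, we may assume that both groups are given as graphs of free groups with cyclic edge groups. The algorithm of Diao and Feighn \cite{DF} computes their Grushko decompositions. The case of cyclic groups is clear, so by Proposition \ref{prop:free} it is enough to compare one-ended groups.

Barrett's algorithms \cite{Bar} decide whether a one-ended hyperbolic group is virtually a closed surface group and, if it is not, compute the splitting of Theorem \ref{thm:jsj}. The groups of the first kind form one commensurability class. For the others, we compute the splittings of finite index subgroups until we reach standard amalgams $X$ and $X'$, as we must by Lemma \ref{lem:standard}. Bases of the vertex groups are found by search, and surface pieces are recognised by Whitehead's algorithm.

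Now go through the finitely many colourings of $X\sqcup X'$ in which some colour occurs on both sides. For each one, check (B1). For each pair $e,e'$ of flags of rigid pieces with the same colour, check condition (1) of Lemma \ref{lem:B3} using Lemma \ref{lem:decide}. If it holds, we obtain a flag of type $(e,e')$ with its minimal exponents $d,d'$, and by \eqref{eq:lambda} condition (2) of Lemma \ref{lem:B3} becomes $d\,x(e)=d'x(e')$. Together with (B2), these equations form an explicit linear system with rational coefficients. Linear programming decides whether it has a positive solution. By Theorem \ref{thm:crit}, the groups are commensurable if and only if some colouring passes all these tests.
\end{proof}

\end{document}
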